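\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\HH{{\mathbb H}}
\def\Hcal{{\mathcal H}}
\def\vol{\operatorname{vol}}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}

\begin{document}

\title{Negatively curved Einstein manifolds have no Weyl energy gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge4$ we construct closed Einstein manifolds that admit no hyperbolic metric, although their injectivity radius is arbitrarily large, their curvature is arbitrarily close to $-1$, and the $L^{n/2}$ norm of their Weyl tensor is arbitrarily small.
\end{abstract}

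\maketitle

The {\em Weyl energy} of a closed Riemannian $n$-manifold is $\int|W|^{n/2}$, where $W$ is the Weyl tensor. An Einstein metric with $\Ric=-(n-1)g$ has zero energy exactly when it is hyperbolic. The {\em gap problem} asks whether such a metric must be hyperbolic as soon as its energy is below a threshold that depends only on $n$ and a lower bound for the injectivity radius. The answer is no.

\begin{theorem}\label{main}
Suppose $n\ge4$ and $\epsilon>0$. Then there is a closed, connected, orientable $n$-manifold $X$, not homotopy equivalent to a closed hyperbolic manifold, with a metric $g$ such that $\Ric(g)=-(n-1)g$ and
\begin{enumerate}
\item[(E1)] the sectional curvatures lie in $(-1-\epsilon,-1+\epsilon)$, and the injectivity radius exceeds $1/\epsilon$;
\item[(E2)] $\int_X|W|^p\,d\!\vol<\epsilon$ for every $p\ge2$, and in particular for $p=n/2$.
\end{enumerate}
Moreover $X$ has a second metric that satisfies {\rm(E1)} and has constant curvature $-1$ outside a set of volume less than $\epsilon$.
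\end{theorem}

The integral in (E2) is not divided by the volume of $X$. One consequence is that the energies of negatively curved Einstein $n$-manifolds are dense in $[0,\infty)$, see (\ref{dense}).

For positive Einstein constant there are gap theorems of this kind \cite{Sh}, \cite{Si}. The corresponding rigidity theorems in negative curvature assume an upper bound on diameter or volume \cite{Gr}, \cite{Sh}, \cite{Ye}. Gromov and Thurston \cite{GT} showed that pointwise pinching alone does not imply the existence of a hyperbolic metric. Negatively curved Einstein metrics on some of their manifolds were found by Fine and Premoselli \cite{FP} for $n=4$, and by Hamenst\"adt and J\"ackel \cite{HJ2} for all $n\ge4$. Those metrics do not have small energy. The Einstein Dehn fillings of Anderson \cite{An} and Bamler \cite{Ba} do, but they contain collapsed regions and are not negatively curved. To our knowledge the problem was undecided both for non-collapsed and for negatively curved metrics.

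The manifold $X$ is first built as a hyperbolic cone manifold, out of four copies of a manifold with corners called a {\em block} (\ref{block}). Its singular locus is two copies of a closed hyperbolic $(n-2)$-manifold $\Sigma$, and the cone angles are $2\pi\pm4\delta$. The main point, (\ref{blocksexist}), is that $\delta$ can be made arbitrarily small while $\Sigma$ {\em stays the same}. We tilt arithmetic hyperplanes about the boundary of a fixed hypersurface. Subgroup separability then removes all unwanted intersections without unwrapping that hypersurface.

Smoothing the cone singularities changes the curvature by $O(\delta)$ on a set of bounded volume. In section (\ref{rigidsec}) we show that $X$ is not hyperbolic, and in section (\ref{einsteinsec}) we perturb the smoothed metric to an Einstein metric. Section (\ref{compare}) compares these examples with earlier ones.

\section{Cone manifolds made of four blocks}

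This section defines blocks, assembles them into cone manifolds, and smooths the result. Throughout, $n\ge4$, and $c$ denotes a positive constant that depends only on $n$ and may change from line to line. A {\em face} always has codimension one.

\begin{definition}\label{block}
Suppose $R\ge10$ and $0<\delta\le\pi/4$. Suppose $V$ is a compact, connected, hyperbolic $(n-1)$-manifold with non-empty totally geodesic boundary $\Sigma$. A {\em $(V,R,\delta)$-block} is a compact, orientable, hyperbolic $n$-manifold with corners $B=\tilde B/\pi_1B$, where $\tilde B\subset\HH^n$ is a convex polyhedron, together with a decomposition
$$\partial B=V^+\cup V^-\cup Y$$
such that
\begin{enumerate}
\item[(B1)] $V^+$ and $V^-$ are disjoint faces, each identified isometrically with $V$, and $Y$ is the union of the remaining faces;
\item[(B2)] $Y$ meets $V^{\pm}$ along $\Sigma^{\pm}=\partial V^{\pm}$ with dihedral angle $\pi/2\pm\delta$;
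\item[(B3)] if two distinct faces of $\tilde B$ are less than $R$ apart then they intersect, and one of them lies over $V^+\cup V^-$ and the other over $Y$;
\item[(B4)] each non-trivial element of $\pi_1B$ moves every point of $\tilde B$ a distance at least $R$.
\end{enumerate}
\end{definition}

The next result is proved in section (\ref{blocksec}). Note that $V$ is chosen before $\delta$.

\begin{theorem}[block theorem]\label{blocksexist}
For every $R\ge10$ there is a manifold $V$ such that a $(V,R,\delta)$-block exists for every $\delta\in(0,\pi/4]$ with $\tan\delta\in{\mathbb Q}$.
\end{theorem}

A block determines three manifolds. Let $N$ be the double of $V$, a closed, connected, hyperbolic $(n-1)$-manifold.
\begin{itemize}
\item $C$ is the double of $B$ along $Y$. Its boundary consists of two copies $N^{\pm}$ of $N$, bent along $\Sigma^{\pm}$ with interior angle $\pi\pm2\delta$.
\item $M$ is obtained from $C$ by identifying $N^+$ with $N^-$. The two angles add up to $2\pi$, so $M$ is a closed hyperbolic manifold.
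\item $X$ is the double of $C$ along $\partial C$. We write $\tau$ for the reflection of $X$ that exchanges the two copies of $C$.
\end{itemize}
Explicitly, $X=(B\times\{0,1\}^2)/\!\sim$, where $(x,0,b)\sim(x,1,b)$ for $x\in Y$, and $(x,a,0)\sim(x,a,1)$ for $x\in V^+\cup V^-$. The manifold $X$ is closed, connected and orientable. The hypersurface $N^+$ is two-sided and does not separate $X$. The {\em cone metric} on $X$ is the path metric induced from $B$.

\begin{lemma}\label{cone}
The cone metric is hyperbolic away from $\Sigma^+\cup\Sigma^-$. The neighborhoods of $\Sigma^{\pm}$ of radius $2$ are disjoint copies of $\Sigma\times D^2$, on which the metric is
\begin{equation}\label{tube}
dr^2+\lambda_{\pm}^2\sinh^2r\;d\varphi^2+\cosh^2r\;g_{\Sigma},\qquad \lambda_{\pm}=1\pm2\delta/\pi,
\end{equation}
with $\varphi\in{\mathbb R}/2\pi{\mathbb Z}$. Every essential loop in $X$ has length at least $R$.
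\end{lemma}

\begin{proof}
Doubling along a totally geodesic face creates no singularity in the interior of that face. By (B3), the only faces of $\tilde B$ less than $R$ from a corner are the two that contain it, and distinct corners are at least $R$ apart. So the neighborhoods of $\Sigma^{\pm}$ in $B$ of radius $2$ are disjoint, embedded sectors of angle $\pi/2\pm\delta$. Four such sectors, in Fermi coordinates, give (\ref{tube}).

Suppose $\gamma$ is a loop in $X$ of length less than $R$. The space $(\tilde B\times\{0,1\}^2)/\!\sim$ is a regular cover of $X$ with deck group $\pi_1B$. By (B4), $\gamma$ lifts to a loop in this cover. Let $\gamma'$ be the projection of that loop to $\tilde B$. By (B3), $\gamma'$ meets at most two faces. If it meets two, then they intersect and no third face meets their intersection.

Delete from $\tilde B$ all the faces that $\gamma'$ misses. What remains is a convex set $U$, and some point $o\in U$ lies on every face that was not deleted. Contracting $U$ to $o$ along geodesics keeps each of these faces inside itself. It therefore induces a deformation retraction of $(U\times\{0,1\}^2)/\!\sim$ onto a finite set. This space contains the lift of $\gamma$, so $\gamma$ is null-homotopic.
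\end{proof}

Fix a smooth function $\psi:{\mathbb R}\to[0,1]$ that is $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$. For $0<\rho\le1$, define the {\em smoothed metric} $g_{\rho}$ on $X$ by replacing the constant $\lambda_{\pm}$ in (\ref{tube}) with the function
$$\lambda(r)=1\pm\frac{2\delta}{\pi}\,\psi(r/\rho).$$
Near $r=0$ this is the non-singular hyperbolic metric. Hence $g_\rho$ is smooth, for the smooth structure in which $(r,\varphi)$ are polar coordinates on $D^2$. The reflection $\tau$ is an isometry of $g_\rho$.

For any metric $g$, let $T(g)$ be the curvature tensor of $g$ minus the algebraic curvature tensor that has constant curvature $-1$ with respect to $g$.

\begin{lemma}\label{smooth}
The smoothed metrics have the following properties.
\begin{enumerate}
\item[(G1)] $g_\rho$ is hyperbolic outside a set of volume at most $c\rho^2\vol(\Sigma)$.
\item[(G2)] The sectional curvatures of $g_\rho$ differ from $-1$ by at most $c\delta/\rho^2$.
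\item[(G3)] Every essential loop has $g_\rho$-length at least $2R/3$.
\item[(G4)] $|\nabla^jT(g_1)|\le c\delta$ for $0\le j\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The metric is hyperbolic except on the two shells $\rho/2\le r\le\rho$. Since $1/2\le\lambda\le3/2$, this gives (G1). Since $\lambda/\lambda_{\pm}\ge2/3$, (G3) follows from (\ref{cone}).

On a shell the metric is a doubly warped product. An orthonormal frame adapted to $r$, $\varphi$ and $\Sigma$ diagonalizes its curvature operator. With $f=\lambda\sinh r$, the eigenvalues are $-1$ and
$$-\frac{f''}{f}=-1-\frac{2\lambda'}{\lambda}\coth r-\frac{\lambda''}{\lambda},
\qquad
-\frac{f'}{f}\tanh r=-1-\frac{\lambda'}{\lambda}\tanh r.$$
On the shell $|\lambda'|\le c\delta/\rho$, $|\lambda''|\le c\delta/\rho^2$ and $\coth r\le c/\rho$. This proves (G2).

Now take $\rho=1$. Locally the metric on a shell is a model that depends only on $n$ and $\pm\delta$, and is homogeneous on each level set of $r\in[1/2,1]$. The model depends smoothly on $\delta$ and is hyperbolic when $\delta=0$. This proves (G4).
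\end{proof}

\section{Constructing blocks}\label{blocksec}

The goal of this section is (\ref{blocksexist}). We work with the bilinear form
$$\langle x,y\rangle=-\sqrt2\,x_0y_0+x_1y_1+\cdots+x_ny_n$$
over $k={\mathbb Q}(\sqrt2)$, and the model $\HH^n=\{x:\langle x,x\rangle=-1,\ x_0>0\}$. Let $\Gamma_0$ be the group of orientation-preserving isometries with entries in ${\mathbb Z}[\sqrt2]$. We use three known facts about a subgroup $\Gamma$ of finite index in $\Gamma_0$.
\begin{enumerate}
\item[(A1)] $\Gamma$ is a cocompact lattice. If a totally geodesic subspace of $\HH^n$ is defined by linear equations over $k$, then its stabilizer in $\Gamma$ acts cocompactly on it \cite{BH}.
\item[(A2)] Every quasiconvex subgroup of $\Gamma$ is closed in the profinite topology. This is due to Bergeron, Haglund and Wise \cite{BHW}.
\item[(A3)] Every product of finitely many quasiconvex subgroups of $\Gamma$ is closed in the profinite topology. Minasyan \cite{Mi} proved this for all word-hyperbolic groups that satisfy (A2).
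\end{enumerate}

Scott \cite{Sc} used separability to embed one compact piece in a finite cover. For its use in controlling how several convex pieces meet, see Baker and Cooper \cite{BC1}, \cite{BC2}. We need a version in which a given subgroup $K$ lifts to the cover.

\begin{lemma}\label{separate}
Suppose $\Gamma$ has finite index in $\Gamma_0$, that $K\subset\Gamma$ is a quasiconvex subgroup, and that $R>0$. Suppose $A_0,\dots,A_m\subset\HH^n$ are non-empty closed convex sets, and $L_i\subset\Gamma$ is a subgroup that acts cocompactly on $A_i$. Then there is a subgroup $\Gamma'\supset K$ of finite index in $\Gamma$ such that
$$g\in\Gamma'\ \text{ and }\ d(A_i,gA_j)<R\quad\Longrightarrow\quad g\in L_iKL_j.$$
\end{lemma}

\begin{proof}
Each $L_i$ is quasiconvex. By cocompactness and discreteness, the set of $g\in\Gamma$ with $d(A_i,gA_j)<R$ is a union of finitely many double cosets $L_ifL_j$. Consider those of the finitely many triples $(i,j,f)$ for which $f\notin L_iKL_j$. By (A3) there is a normal subgroup $\Gamma_*$ of finite index with $f\notin L_iKL_j\Gamma_*$ for all of these triples. Set $\Gamma'=K\Gamma_*$.

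Suppose $g\in\Gamma'$ lies in one of the double cosets $L_ifL_j$. Then $f\in L_iK\Gamma_*L_j=L_iKL_j\Gamma_*$. By the choice of $\Gamma_*$ we have $f\in L_iKL_j$, and so $g\in L_iKL_j$.
\end{proof}

\begin{proof}[Proof of (\ref{blocksexist})]
Let $e$ and $u$ be the unit vectors along the $x_n$ and $x_{n-1}$ axes. Set $H=\HH^n\cap e^{\perp}$ and $P=H\cap u^{\perp}$. Choose $D$ with $\cosh D\ge2\cosh R+1$.

\medskip
{\bf Step 1.} {\em The manifold $V$.}
Only finitely many conjugacy classes in $\Gamma_0$ move some point less than $R$. By residual finiteness, there is a subgroup $\Gamma$ of finite index in which each non-trivial element moves every point at least $R$. Apply (\ref{separate}) with $K=1$, the single set $A_0=P$, and the constant $D$. After shrinking $\Gamma$ we may thus assume that distinct $\Gamma$-translates of $P$ are at least $D$ apart.

The group $\Lambda=\{g\in\Gamma:ge=e\}$ acts freely and cocompactly on $H$. Let $\tilde V$ be the closure of a component of $H\setminus\Lambda P$, and let $K$ be its stabilizer in $\Lambda$. Then $V=\tilde V/K$ is a component of the result of cutting $H/\Lambda$ along a closed, embedded, totally geodesic hypersurface. So $V$ is compact, with non-empty totally geodesic boundary. Nothing so far depends on $\delta$.

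Let $P_i$, $i\in I$, be the boundary components of $\tilde V$, and let $u_i\in e^{\perp}$ be the inward unit normal to $P_i$. Each $u_i$ is a $\Lambda$-translate of $\pm u$, so its coordinates lie in $k$. The group $K$ permutes the $u_i$ with finitely many orbits. For $i\ne j$,
$$\langle u_i,u_j\rangle=-\cosh d(P_i,P_j)\le-\cosh D.$$

\medskip
{\bf Step 2.} {\em Tilted hyperplanes.}
Given $\delta\in(0,\pi/4]$ with rational tangent, define
$$v_i=(\cos\delta)\,u_i+(\sin\delta)\,e,\qquad H_i=\HH^n\cap v_i^{\perp}.$$
The unit vector $v_i$ is proportional to $u_i+(\tan\delta)e$. Hence $H_i$ is defined over $k$, and its stabilizer in $\Gamma$ acts cocompactly on it. The group $K$ permutes the $H_i$. We have
\begin{equation}\label{slice}
H_i\cap H=P_i,\qquad \tilde V=\{x\in H:\langle x,v_i\rangle\ge0\ \text{ for all } i\}.
\end{equation}
For $i\ne j$,
$$\langle v_i,v_j\rangle\le-\cos^2\!\delta\,\cosh D+\sin^2\!\delta\le\tfrac12(1-\cosh D)\le-\cosh R.$$
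Therefore $d(H_i,H_j)\ge R$.

\medskip
{\bf Step 3.} {\em Removing other intersections.}
Apply (\ref{separate}) to $K$, with $A_0=\tilde V$ and $L_0=K$. For the remaining $A_j$ take one hyperplane from each $K$-orbit of the $H_i$, and let $L_j$ be its stabilizer in $\Gamma$. This gives a subgroup $\Gamma'$. Let $\Hcal$ be the set of all $\Gamma'$-translates of the $H_i$. We claim:
\begin{enumerate}
\item[(S1)] if $g\in\Gamma'$ and $d(\tilde V,g\tilde V)<R$, then $g\in K$;
\item[(S2)] distinct members of $\Hcal$ are at least $R$ apart;
\item[(S3)] a member of $\Hcal$ that is less than $R$ from $\tilde V$ is one of the $H_i$.
\end{enumerate}
The first is immediate. For (S2), suppose $i,j\ge1$ and $g\in\Gamma'$, with $d(A_i,gA_j)<R$. Write $g=a\kappa b$ with $a\in L_i$, $\kappa\in K$ and $b\in L_j$. Then $d(A_i,\kappa A_j)<R$, so $\kappa A_j=A_i$ by Step 2, and hence $gA_j=A_i$. For (S3), if $d(\tilde V,gA_j)<R$ then $g\in KL_j$, so $gA_j$ is a $K$-translate of $A_j$.

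By (S3) and (\ref{slice}), the interior of $\tilde V$ misses every member of $\Hcal$. Let $\tilde Z$ be the closure of the component of $\HH^n\setminus\bigcup\Hcal$ that contains it, and let $\Delta\supset K$ be the stabilizer of $\tilde Z$ in $\Gamma'$. By (S2), $\Hcal$ projects to a closed, embedded hypersurface in $\HH^n/\Gamma'$. So $Z=\tilde Z/\Delta$ is a compact hyperbolic manifold with totally geodesic boundary. Each $H_i$ is a boundary component of $\tilde Z$, and $\tilde Z\cap H=\tilde V$ by (\ref{slice}). By (S1), $V$ is properly embedded in $Z$. It is two-sided because $K$ fixes $e$.

\medskip
{\bf Step 4.} {\em We may assume $V$ does not separate $Z$.}
Suppose it does, so that $\Delta=\Delta_1*_K\Delta_2$. Here $\Delta_1$ and $\Delta_2$ are the stabilizers of the two components of $\tilde Z\setminus\Delta\tilde V$ adjacent to $\tilde V$, and they act cocompactly on the closures of these components.

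If $\Delta_j=K$, then $\tilde V$ is the only translate of $\tilde V$ adjacent to the corresponding component. That component is then all of $\tilde Z$ on one side of $H$. It contains half of some $H_i$, and so contains points arbitrarily far from $\tilde V$. This contradicts cocompactness. Hence $\Delta_j\ne K$ for $j=1,2$.

By (A2) there is a homomorphism $\phi$ from $\Delta$ onto a finite group with $\phi(\Delta_j)\ne\phi(K)$ for $j=1,2$. Let $\hat Z$ be the regular cover of $Z$ given by $\ker\phi$. Consider the finite graph dual to the pre-image of $V$ in $\hat Z$. Its vertices have valence $[\phi(\Delta_j):\phi(K)]\ge2$, so it contains a circuit. The deck group is transitive on edges, so no edge separates. In particular the image $\hat V$ of $\tilde V$ does not separate $\hat Z$.

The hypersurface $\hat V$ is invariant under $\phi(K)$. Therefore $\hat V/\phi(K)=V$ does not separate $\hat Z/\phi(K)$. Replace $\Delta$ by $K\cdot\ker\phi$. This changes neither $\tilde Z$ nor $V$, and (S1)--(S3) still apply.

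\medskip
{\bf Step 5.} {\em The block.}
Let $B$ be the result of cutting $Z$ along $V$. It is compact, connected and orientable. Let $V^{\pm}$ be the copy of $V$ on the side to which $\pm e$ points, and let $Y$ be the part of $\partial B$ that comes from $\partial Z$. Then (B1) holds.

The closure $\tilde B$ of a component of $\tilde Z\setminus\Delta\tilde V$ is an intersection of half-spaces, because $g\tilde V=\tilde Z\cap gH$ for $g\in\Delta$. So it is a convex polyhedron, and it is the universal cover of $B$. Along $P_i$ the inward normals of the two faces are $\pm e$ and $v_i$. The dihedral angle therefore has cosine $-\langle\pm e,v_i\rangle=\mp\sin\delta$, which gives (B2). Condition (B3) follows from (S1)--(S3), and (B4) from the choice of $\Gamma$.
\end{proof}

\section{The manifold $X$ is not hyperbolic}\label{rigidsec}

A hyperbolic structure on $X$ would allow us to straighten the bent hypersurface $N$ inside the rigid manifold $M$. The use of a reflection together with Mostow rigidity in dimensions $n$ and $n-1$ is due to Gromov and Thurston \cite{GT}. Recall that Mostow's theorem \cite{Mo} says every isomorphism between the fundamental groups of closed hyperbolic manifolds of dimension at least $3$ is induced by an isometry.

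\begin{theorem}\label{nothyp}
Suppose $X$ is made from a block and $g_1$ has negative curvature. Then $X$ is not homotopy equivalent to a closed hyperbolic manifold.
\end{theorem}

\begin{proof}
Suppose otherwise. Then $G=\pi_1X$ acts freely, properly and cocompactly by isometries on $\HH^n$. Give the universal cover $\tilde X$ the metric lifted from $g_1$. There is a $G$-equivariant homeomorphism $F:\partial\tilde X\to\partial\HH^n$ between the spheres at infinity.

The fixed set of $\tau$ is $N^+\sqcup N^-$, so this hypersurface is totally geodesic. Call a component $S\subset\tilde X$ of its pre-image a {\em mirror}. Let $\tau_S$ be the lift of $\tau$ that fixes $S$ pointwise. It normalizes $G$. By Mostow rigidity, the automorphism of $G$ that it induces is conjugation by an isometry $\sigma$ of $\HH^n$. The maps $F\tau_S$ and $\sigma F$ agree on the attracting fixed points of elements of $G$. These points are dense, so $\sigma=F\tau_SF^{-1}$ on $\partial\HH^n$.

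Thus $\sigma$ is an isometric involution whose fixed set at infinity is $F(\partial S)$, a topological $(n-2)$-sphere. It follows that $\sigma$ is the reflection in a hyperplane $S'$ with $\partial S'=F(\partial S)$.

The distance between distinct mirrors is bounded below. Since the curvature is negative, their spheres at infinity are disjoint. Hence the hyperplanes $S'$ are pairwise disjoint, and $S$ and $S'$ have the same stabilizer in $G$. This stabilizer is the fundamental group of a closed aspherical $(n-1)$-manifold, so it acts cocompactly on $S'$. The hyperplanes therefore project to a closed, embedded hypersurface in $\HH^n/G$.

A mirror separates two others exactly when its sphere at infinity separates theirs, and the same is true of the hyperplanes. So $S\mapsto S'$ induces a $G$-equivariant isomorphism of the dual trees. Cut $\HH^n/G$ along the hypersurface, and let $C'$ be the piece that corresponds to one copy of $C$. It is a compact hyperbolic manifold with two totally geodesic boundary components. There is an isomorphism $\pi_1C\cong\pi_1C'$ that takes the subgroups $\pi_1N^{\pm}$ to the boundary subgroups.

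Since $n-1\ge3$, the identification $\pi_1N^+\cong\pi_1N^-$ used to form $M$ is induced by an isometry between the boundary components of $C'$. Gluing by this isometry gives a closed hyperbolic manifold $M'$. The groups $\pi_1M$ and $\pi_1M'$ are the same HNN extension of $\pi_1C$, and in $M'$ the subgroup $\pi_1N$ is carried by a totally geodesic hypersurface. By Mostow rigidity, the limit set of $\pi_1N\subset\pi_1M$ lies in the boundary of a hyperplane $\Pi\subset\tilde M=\HH^n$.

The component of the pre-image of $N$ in $\tilde M$ preserved by $\pi_1N$ is a union of totally geodesic copies of the universal cover of $V$. Since $V$ is compact, each copy has at least two boundary components. These are $(n-2)$-planes whose spheres at infinity lie in the limit set, so they lie in $\Pi$. Two of them span the hyperplane containing the copy. Hence every copy lies in $\Pi$. But adjacent copies meet at an angle $\pi+2\delta$ with $0<\delta\le\pi/4$. This is a contradiction.
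\end{proof}

\section{Perturbing to an Einstein metric}\label{einsteinsec}

We have no control over the volume or diameter of $X$, so the estimates in this section must not involve them. The perturbation result (\ref{perturb}) is a version of a theorem of Tian \cite{Ti}; see Hamenst\"adt and J\"ackel \cite{HJ1} for a more general statement. We give a proof because we need an $L^2$ bound on the curvature of the new metric. The gauge is the one used by Biquard \cite{Bi}, and the integral estimate is Koiso's \cite{Ko}.

For tensors on a Riemannian manifold with injectivity radius at least $1$, define
$$\|h\|_0=\|h\|_{C^{0,1/2}}+\|h\|_{L^2},\qquad \|h\|_2=\|h\|_{C^{2,1/2}}+\|h\|_{H^2}.$$
The H\"older norms are suprema over normal coordinate balls of radius $1/2$. The $L^2$ and $H^2$ norms are taken over the whole manifold.

\begin{proposition}\label{perturb}
There is $\eta=\eta(n)>0$ with the following property. Suppose $(X,g)$ is a closed $n$-manifold with injectivity radius at least $1$, that $|\nabla^j\Rm|\le1$ for $1\le j\le3$, and that $\|T(g)\|_0\le\eta$. Then there is a smooth metric $g'$ with $\Ric(g')=-(n-1)g'$ and
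$$\|g'-g\|_2+\sup|W(g')|+\|W(g')\|_{L^2}\ \le\ c\,\|T(g)\|_0.$$
\end{proposition}

\begin{proof}
For a symmetric $2$-tensor $h$ put $\beta_g(h)=-\dv_gh+\frac12\,d\tr_gh$. For a $1$-form $\omega$ let $D_g\omega$ be the symmetric part of $\nabla\omega$. We solve $\Phi(h)=0$, where
$$\Phi(h)=\Ric(g+h)+(n-1)(g+h)+D_{g+h}\,\beta_g(h).$$
Write $\Phi(h)=E+Lh+Q(h)$, with $E=\Phi(0)$ and $L$ the linearization at $0$. The tensor $E$ is a trace of $T(g)$, so $\|E\|_0\le c\|T(g)\|_0$.

\medskip
{\bf Step 1.} {\em The linear estimate.}
By \cite[1.174]{Be}, $L=\frac12\Delta_L+(n-1)$, where $\Delta_L$ is the Lichnerowicz Laplacian. Since $|T(g)|\le c\eta$, this reads
$$2Lh=\nabla^*\nabla h-2h+2(\tr h)g+O(\eta)h,$$
where the last term has order zero. Set $(d^{\nabla}h)_{ijl}=\nabla_ih_{jl}-\nabla_jh_{il}$. Integrating by parts and commuting derivatives gives
$$0\le\int\tfrac12|d^{\nabla}h|^2+|\dv h|^2=\int|\nabla h|^2-n|h|^2+(\tr h)^2+O(\eta)|h|^2.$$
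Combining the two formulas, for small $\eta$ we obtain
$$2\int\langle Lh,h\rangle\ \ge\ \int(n-2-c\eta)|h|^2+(\tr h)^2\ \ge\ \int|h|^2.$$
Hence $\|h\|_{L^2}\le2\|Lh\|_{L^2}$. The operator $L$ is elliptic and self-adjoint, so it is an isomorphism $C^{2,1/2}\to C^{0,1/2}$.

The hypotheses bound the coefficients of $L$ uniformly in normal coordinates. For concentric balls $U'\subset U$ of radii $1/2$ and $1$, the interior elliptic estimates are
\begin{align*}
\|h\|_{C^{2,1/2}(U')}&\le c\left(\|Lh\|_{C^{0,1/2}(U)}+\|h\|_{L^2(U)}\right),\\
\|h\|_{H^2(U')}&\le c\left(\|Lh\|_{L^2(U)}+\|h\|_{L^2(U)}\right).
\end{align*}
Take the supremum of the first over all centers. Square the second and sum it over the centers in a maximal $1/2$-separated set; the balls $U$ then overlap with multiplicity at most $c$. Together with the $L^2$ bound, this gives
\begin{equation}\label{linear}
\|h\|_2\le c\,\|Lh\|_0.
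\end{equation}

\medskip
{\bf Step 2.} {\em Solving $\Phi(h)=0$.}
At each point, $Q(h)$ is a universal smooth function of $(h,\nabla h,\nabla^2h)$ that vanishes to second order at the origin. So, when $\|h\|_2$ and $\|h'\|_2$ are less than a constant depending only on $n$,
\begin{equation}\label{quadratic}
\|Q(h)-Q(h')\|_0\le c\,(\|h\|_2+\|h'\|_2)\,\|h-h'\|_2.
\end{equation}
For the $L^2$ part of the norm, one factor is estimated by its supremum and the other in $L^2$, so the volume does not enter.

By (\ref{linear}) and (\ref{quadratic}), if $\eta$ is small then $h\mapsto-L^{-1}(E+Q(h))$ is a contraction of the ball $\|h\|_2\le2\|L^{-1}E\|_2$. Its fixed point satisfies $\Phi(h)=0$ and $\|h\|_2\le c\|T(g)\|_0$. The equation is elliptic at small $h$, so $h$ is smooth. Put $g'=g+h$.

\medskip
{\bf Step 3.} {\em The metric $g'$ is Einstein.}
Let $\omega=\beta_g(h)$. The operator $\beta_{g'}$ annihilates $g'$, and it annihilates $\Ric(g')$ by the Bianchi identity. Applying it to $\Phi(h)=0$ gives
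$$0=2\beta_{g'}D_{g'}\omega=\nabla^*\nabla\omega-\Ric(\omega),$$
where the right side is computed with $g'$. For small $\eta$ the Ricci curvature of $g'$ is negative. Pairing with $\omega$ and integrating shows $\omega=0$. Thus $\Ric(g')=-(n-1)g'$.

For such a metric $W(g')=T(g')$. At each point
$$|T(g')|\le c\left(|T(g)|+|h|+|\nabla h|+|\nabla^2h|\right),$$
and the bounds on $W(g')$ follow.
\end{proof}

\begin{proof}[Proof of (\ref{main})]
We may assume $\epsilon<1$. Choose $R\ge10$ with $R>4/\epsilon$, and let $V$ be given by (\ref{blocksexist}). This fixes $\Sigma=\partial V$. For each positive integer $m$, set $\delta=\arctan(1/m)$ and form $X$ from a $(V,R,\delta)$-block. We show that $X$ has the required properties when $m$ is large.

In a closed manifold of negative curvature, the injectivity radius is half the length of the shortest essential loop. By (G2) and (G3), for large $m$ the metric $g_1$ is negatively curved and has injectivity radius at least $R/3$. By (\ref{nothyp}), $X$ is not homotopy equivalent to a closed hyperbolic manifold. By (G1) and (G4),
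$$\|T(g_1)\|_0\le c\left(1+\vol(\Sigma)^{1/2}\right)\delta.$$
Since $\Sigma$ does not depend on $m$, the right side tends to $0$. So for large $m$, (\ref{perturb}) gives an Einstein metric $g$ with
$$\|g-g_1\|_2+\sup|W(g)|+\|W(g)\|_{L^2}\le b\,\delta,$$
where $b$ is independent of $m$. Hence $\int|W(g)|^p\le(b\delta)^p$ for all $p\ge2$, and (E2) holds once $b\delta<\epsilon$. The sectional curvatures of $g$ tend uniformly to $-1$. For large $m$, lengths in $g$ are at least $3/4$ of lengths in $g_1$, so the injectivity radius of $g$ is at least $R/4$. This proves (E1).

For the second metric take $g_\rho$ with $\rho=\delta^{1/4}$. By (\ref{smooth}) its curvatures are within $c\delta^{1/2}$ of $-1$, and it is hyperbolic outside a set of volume at most $c\delta^{1/2}\vol(\Sigma)$. For large $m$ its injectivity radius is at least $R/3$.
\end{proof}

\begin{corollary}\label{dense}
For every $n\ge4$ and $\epsilon>0$, the Weyl energies of closed $n$-manifolds that satisfy $\Ric=-(n-1)g$ and {\rm(E1)} form a dense subset of $[0,\infty)$.
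\end{corollary}

\begin{proof}
The energy $w$ of the metric in (\ref{main}) is positive, because the metric is not hyperbolic, and it can be made arbitrarily small. The hypersurface $N^+$ is two-sided and non-separating, so $X$ has a connected cyclic cover of every degree $d$. This cover satisfies (E1) and has energy $dw$.
\end{proof}

When $n=4$ and $\Ric=-3g$, the Chern--Gauss--Bonnet formula \cite{Be} says
$$\tfrac{4\pi^2}{3}\,\chi(X)-\vol(X)=\tfrac16\int_X|W|^2,$$
where $W$ is regarded as an operator on $2$-forms. So $\vol(X)\le\frac{4\pi^2}{3}\chi(X)$, with equality only for hyperbolic metrics. By (\ref{dense}), the deficit in this inequality takes a dense set of values in $[0,\infty)$, even among Einstein metrics that satisfy (E1).

\section{Comparison with earlier examples}\label{compare}

Gromov and Thurston \cite{GT} obtain cone manifolds from branched covers and from manifolds with dihedral symmetry. The cone angles are rational multiples of $2\pi$. An angle close to $2\pi$ requires a rotation of large order, and the construction gives no bound on the volume of the singular locus as that order grows. For us the relevant quantity is $\delta^2\vol(\Sigma)$, so a small angle defect alone is not enough. Blocks need no rotational symmetry. They all come from one quadratic form, and $\Sigma$ is fixed before $\delta$ is chosen.

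The closed manifold $M$ is the double of a piece cut from an arithmetic manifold along separated rational hyperplanes. This operation is due to Agol \cite{Ag}, and was extended to all dimensions in \cite{BT} and \cite{BHW}. There it produces short closed geodesics. Here it realizes arbitrarily small bendings, in the sense of Johnson and Millson \cite{JM}, of one hypersurface $N$ inside closed hyperbolic manifolds.

The Einstein metrics of \cite{FP} and \cite{HJ2} live on branched covers of fixed degree. Near the branch locus they approach a fixed non-hyperbolic Einstein model, so their Weyl tensor is not small, either pointwise or in $L^{n/2}$. Hamenst\"adt and J\"ackel also use subgroup separability, to make the tube about the branch locus wide, which makes the error in the Einstein equation small in $L^2$. In our construction the whole tensor $T$ is small in $L^2$. No Einstein model is needed, and a tube of radius $1$ suffices.

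In the Dehn fillings of \cite{An} and \cite{Ba}, the Weyl tensor has size about $1$ near the core tori, and the energy is small because those tori have small volume. The fundamental groups contain ${\mathbb Z}^{n-2}$. Theorem (\ref{main}) shows that excluding collapse, and even imposing almost constant negative curvature, does not restore a gap.

\end{document}
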